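\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[vlined,ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newcommand{\softO}{\widetilde{O}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{Near-Optimal Sensitivity Oracles for Approximate Distances under Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $n$-vertex graph with polynomially bounded weights, and let $f\ge 1$ and $\epsilon>0$ be arbitrary constants. We give two oracles that report approximate distances in \emph{polylogarithmic} time after the failure of any $f$ edges or vertices. The first is for \emph{directed} graphs and a fixed source, and has stretch $1+\epsilon$ and size $\softO(n)$. It also yields a subgraph with $\softO(n)$ edges and the same stretch. In directed graphs such bounds were known only for one failure. The second is for \emph{all pairs} of vertices of an undirected graph, and has stretch $2k-1+\epsilon$ and size $\softO(n^{1+1/k})$ for every integer $k\ge 1$. Hence the trade-off of Thorup and Zwick, which is optimal under the girth conjecture, survives any constant number of failures, up to $\epsilon$ and logarithmic factors. Both oracles report paths and are correct on every query. Both rest on an exchange lemma for walks that avoid different failure sets. A short lower bound shows that the size of the first oracle must grow exponentially with $f$.
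\end{abstract}

\section{Introduction}
When nothing fails, the space needed for fast distance queries is well understood. Distances from one source fit in an array of $n$ entries. For all pairs in an undirected graph, Thorup and Zwick \cite{TZ05} obtain stretch $2k-1$ with size $O(kn^{1+1/k})$ and query time $O(k)$. They also show that any stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits under the girth conjecture of Erd\H{o}s, which is a theorem for $k=1,2,3,5$. A \emph{distance sensitivity oracle} answers the same queries after the removal of a few edges or vertices, which are named in the query. The basic question about such oracles is how much of the fault-free performance must be given up. We show that, for any constant number of failures, it is enough to give up $\epsilon$ in the stretch and polylogarithmic factors in size and query time.

\subsection{Related work.}
An \emph{$f$-fault-tolerant $\alpha$-single-source distance oracle} ($f$-FT $\alpha$-SSDO) for a graph $G$ with source $s$ receives a vertex $t$ and a set $F$ of at most $f$ edges and vertices. It returns a value between $d_{G-F}(s,t)$ and $\alpha\cdot d_{G-F}(s,t)$. In an \emph{all-pairs} oracle ($f$-FT $\alpha$-APDO) the source is part of the query. An \emph{$f$-FT $\alpha$-approximate shortest-path tree} ($\alpha$-ASPT) is a subgraph $H$ with $d_{H-F}(s,t)\le\alpha\cdot d_{G-F}(s,t)$ for all $t$ and $F$. In this discussion, weights are polynomially bounded and $\epsilon$ is constant.

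Exact single-source oracles need quadratic space already for one failure \cite{DTCR08}. For one failure in an undirected weighted graph, Baswana and Khanna \cite{BK13} obtained stretch $3$ in near-linear space. Bil\`o, Gual\`a, Leucci and Proietti \cite{BGLP16}, whose paper is our starting point, obtained stretch $1+\epsilon$, linear size and logarithmic query time for one edge failure. Baswana, Choudhary, Hussain and Roditty \cite{BCHR20} then gave a $1$-FT $(1+\epsilon)$-SSDO and a $1$-FT $(1+\epsilon)$-ASPT of size $\softO(n)$ for directed graphs; see \cite{HKIM24} for a fast construction. The results in the literature for several failures concern edges of undirected graphs. Near-linear size is achieved with stretch $2f+1$ in \cite{BGLP16b}. Recently Das and Gupta \cite{DG26} achieved stretch $1+\epsilon$ for two edge failures, with size $\softO(n^{3/2})$ and polylogarithmic query time.

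For all pairs and $f$ edge failures, Chechik, Langberg, Peleg and Roditty \cite{CLPR12} obtain size $\softO(fkn^{1+1/k})$ and query time $\softO(f)$, but their stretch is $(8k-2)(f+1)$. For unweighted graphs, Bil\`o et al.\ \cite{BCC24} obtain stretch $3+\epsilon$ with size $\softO(n^{2-\beta/(f+1)})$ and query time $O(n^{\beta})$, where $0<\beta<1/2$. Further trade-offs with polynomial query time appear in \cite{BCC23,BCC24b}. Haeupler, Long, Roeyskoe and Saranurak \cite{HLRS26} obtain stretch $O(k^4)$, size $\softO(f^4n^{1+1/k})$ and query time $\softO(f^5n^{1/k})$. For vertex failures, Long \cite{Long26} obtains stretch $O(k^6)$, size $\softO(f^2n^{1+1/k})$ and the same query time.

Two questions remain. Can the single-source bounds for one failure be kept for any constant number of failures, even in directed graphs? Can a fault-tolerant oracle match the Thorup--Zwick oracle in stretch, size and query time at once? We answer both in the affirmative.

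\subsection{Our results.}
Let the weights lie in $\{0\}\cup[1,W]$, let $f\ge1$ and $0<\epsilon\le1$, and put
\[
\kappa=\frac{f\log(2n)}{\epsilon}.
\]
Our first result (Theorem~\ref{thm:ssdo}) is an $f$-FT $(1+\epsilon)$-SSDO for directed or undirected graphs, of size $n\,\kappa^{O(f^3)}\log(nW)$. The paths that it reports lie in an $f$-FT $(1+\epsilon)$-ASPT of the same size. For weighted directed graphs we know of no earlier subquadratic bound for either object, even with $f=2$.

Our second result (Theorem~\ref{thm:apdo}) is an $f$-FT $(2k-1+\epsilon)$-APDO for undirected graphs, of size $n^{1+1/k}\kappa^{O(f^3)}\log^2(nW)$. For example, stretch $3+\epsilon$ takes space $\softO(n^{3/2})$ for every constant $f$. Both oracles have query time $\kappa^{O(f^3)}\log\log(4nW)$.

The main tool is an exchange lemma (Section~\ref{sec:exchange}). Consider sufficiently many walks from $s$, each avoiding its own failure set. Then one of them can switch to another and follow it to its end, while still avoiding its own failures and paying only a rounding error. The number of walks required depends only on $f$ and on the precision of the rounding. We use the lemma three times. In Section~\ref{sec:tracks} it gives a family of paths of polylogarithmic congestion such that every replacement path can be approximated by polylogarithmically many subpaths of the family and single edges. In Section~\ref{sec:ssdo} it gives small tables from which a query can assemble such a path. In Section~\ref{sec:apdo} it shows that slightly shrunken Thorup--Zwick bunches stay small when we take their union over all failure sets.

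The results are meant for small $f$. The preprocessing enumerates the failure sets and takes expected time $n^{O(f)}\log(nW)$. For large $f$ the bounds of \cite{CLPR12,HLRS26,Long26}, which are polynomial in $f$, are better than ours. For the single-source oracle an exponential dependence on $f$ is unavoidable (Section~\ref{sec:lower}), but we do not claim that the exponent $O(f^3)$ is tight.

\subsection{Other related results.}
With at least quadratic space, undirected graphs have $(1+\epsilon)$-approximate oracles for multiple edge failures \cite{CCFK17} and vertex failures \cite{DGR21}, and exact oracles for multiple edge failures \cite{DR22,DG24}. In directed graphs, reachability from $s$ under $f$ failures is preserved by a subgraph of in-degree $2^f$ \cite{BCR18}. It has an optimal oracle for $f=2$ \cite{Cho16}, and an almost-linear oracle for strong connectivity under $f$ failures was given in \cite{ASW26}.

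Our exchange lemma plays, for approximate distances, the role that the in-degree bound of \cite{BCR18} plays for reachability, although its proof does not use cuts. In Lemma~\ref{lm:table} we branch on the damaged part of a stored path, an idea taken from the fault-tolerant trees of \cite{CCFK17}. The levels, bunches, clusters and stretch analysis of Section~\ref{sec:apdo} follow \cite{TZ05}. The new ingredients there are Lemma~\ref{lm:bunch} and Theorem~\ref{thm:ssdo}.

\subsection{Notation}\label{sec:notation}
Graphs have $n\ge2$ vertices and no loops or parallel edges. Size is measured in words. A path length fits in $O(1)$ words, and arithmetic takes constant time. We abbreviate $d_{G-F}$ to $d_F$.

In Sections~\ref{sec:exchange}--\ref{sec:ssdo}, $G$ is directed and a \emph{failure set} is a set of at most $f$ edges, so there are at most $n^{2f}$ failure sets. This loses no generality. Replace each undirected edge by two opposite edges. Then replace each vertex $v$ by an edge $(v^-,v^+)$ of weight $0$, with $v^-$ receiving the incoming edges and $v^+$ the outgoing ones. In this \emph{split graph}, each original failure becomes at most two edge failures, and the distance from $u$ to $v$ becomes the distance from $u^-$ to $v^+$. We put $\lambda=\lceil Cf\log n\rceil$ for a sufficiently large absolute constant $C$.

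A walk $P$ with $r$ edges has \emph{positions} $0,\dots,r$, each carrying a vertex. Its length is $w(P)$, its part between two positions is $P[p,q]$, and its suffix from $p$ is $P[p,\cdot]$. On a simple path we identify positions with vertices. Concatenation is denoted by $\circ$.

A \emph{route} is a walk divided into consecutive \emph{pieces}, each with at least one edge. A part of a route inherits this division. Given $\gamma>0$, the \emph{cost} of a route is
\[
c(P)=w(P)+\gamma\cdot(\text{number of pieces of }P).
\]
Cost is additive under concatenation. Splitting a route at a position raises the total cost by at most $\gamma$.

\section{The exchange lemma}\label{sec:exchange}
Fix an integer $M\ge1$. An \emph{item} is a triple $(F,A,\mu)$, where $F$ is a failure set, $A$ is a walk that starts at $s$ and avoids $F$, and $\mu$ is a non-increasing map from the positions of $A$ to the \emph{labels} $\{0,\dots,M-1\}$. In an indexed family of items, $i$ \emph{helps} $j$ if there are a position $p$ of $A_j$ and a position $q$ of $A_i$ that carry the same vertex and satisfy
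\[
\mu_i(q)\le\mu_j(p)\qquad\text{and}\qquad A_i[q,\cdot]\text{ avoids }F_j .
\]
In this case $A_j[0,p]\circ A_i[q,\cdot]$ avoids $F_j$ and ends where $A_i$ ends. Every item helps itself. In our applications, a label is a rounded measure of the distance still to be travelled. Let
\[
g(f,M)=\big(4(f+1)M\big)^{f+2}.
\]

\begin{lemma}\label{lm:exchange}
Among any $g(f,M)$ items, some item helps a different one.
\end{lemma}
\begin{proof}
Suppose not. For $i\ne j$, let $z(i,j)$ be the first position $q$ of $A_i$ such that $A_i[q,\cdot]$ avoids $F_j$, and let $m(i,j)=\mu_i(z(i,j))$. The vertex at $z(i,j)$ is $s$ or the head of an edge of $F_j$, so for fixed $j$ it has at most $f+1$ possible values. Since $i$ does not help $j$, we have:
\begin{quote}
$(\ast)$ If position $q$ of $A_i$ and position $p$ of $A_j$ carry the same vertex and $\mu_i(q)\le\mu_j(p)$, then $q<z(i,j)$.
\end{quote}

Let $J_0$ be the whole family. For $r=1,\dots,f+2$ we choose $k_r\in J_{r-1}$ and $J_r\subseteq J_{r-1}\setminus\{k_r\}$ such that
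\begin{itemize}
\item[(i)] $m(j,k_r)\le m(k_r,j)$ for all $j\in J_r$;
\item[(ii)] the vertex at $z(j,k_r)$ and the label $m(j,k_r)$ are the same for all $j\in J_r$.
\end{itemize}
Every pair of items satisfies the inequality in (i) in at least one order. By averaging, some $k_r$ satisfies it with at least half of the other members of $J_{r-1}$. Among those members we keep a largest class satisfying (ii). If $|J_{r-1}|\ge2$, then
\[
|J_r|\ge\frac{|J_{r-1}|-1}{2(f+1)M}\ge\frac{|J_{r-1}|}{4(f+1)M}.
\]
Hence all the choices can be made, and $J_{f+2}$ contains some item $j$.

Two of the $f+2$ positions $z(k_r,j)$ carry the same vertex. Let them belong to $k=k_r$ and $k'=k_{r'}$, with $r<r'$. Both $k'$ and $j$ are in $J_r$. By (ii), position $z(k',k)$ of $A_{k'}$ and position $z(j,k)$ of $A_j$ have the same vertex and label. So $(\ast)$ for the pair $(k',j)$ gives
\begin{equation}\label{eq:order}
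z(k',k)<z(k',j).
\end{equation}
By \eqref{eq:order} and the monotonicity of $\mu_{k'}$, then by (ii), and then by (i),
\[
m(k',j)\le m(k',k)=m(j,k)\le m(k,j).
\]
We can therefore apply $(\ast)$ to the pair $(k',k)$, with $q=z(k',j)$ and $p=z(k,j)$. It gives $z(k',j)<z(k',k)$, which contradicts \eqref{eq:order}.
\end{proof}

\begin{corollary}\label{cor:pairs}
In a family of $N$ items there are at least $N^2/(2g(f,M))$ ordered pairs $(i,j)$, possibly with $i=j$, such that $i$ helps $j$.
\end{corollary}
\begin{proof}
Join two distinct items if one helps the other. This graph has no independent set of size $g=g(f,M)$. By Tur\'an's theorem it has at least $N^2/(2g)-N/2$ edges. Now add the $N$ pairs $(i,i)$.
\end{proof}

\section{A low-congestion family of paths}\label{sec:tracks}
Fix a \emph{scale} $L>0$. A \emph{demand} is a pair $(F,t)$ with $t\ne s$ and $d_F(s,t)\le L$. This section proves the following.

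\begin{proposition}\label{prop:tracks}
For some $K=\kappa^{O(f)}$, one can compute in expected time $n^{O(f)}$ a family of simple paths, called \emph{proper tracks}, such that:
\begin{itemize}
\item[(a)] each has at least two edges, has length at most $L$, and does not contain $s$;
\item[(b)] each vertex lies on at most $K$ of them;
\item[(c)] for each demand $(F,t)$ there is a route from $s$ to $t$ that avoids $F$, has length at most $d_F(s,t)+\epsilon L$, and has at most $K$ pieces, each a single edge or a subpath of a proper track.
\end{itemize}
\end{proposition}

We show how to handle half of any set of $N\le n^{2f+1}$ demands. The parameters are
\begin{gather*}
T=\lambda^2,\qquad \delta=\frac{\epsilon}{8T},\qquad M=\lceil\lambda/\delta\rceil,\qquad g=g(f,M),\\
\theta=\frac1{4g\lambda T},\qquad U=\frac{18fT^2}{\theta},\qquad \gamma=\frac{\epsilon L}{8U},\qquad K=\lceil48U/\epsilon\rceil .
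\end{gather*}
If $U/\epsilon>n$, then the empty family proves the proposition. So we assume $U/\epsilon\le n$, which gives $L\le8n\gamma$.

\subsection{The rerouting algorithm}
For each demand $j=(F_j,t_j)$, fix a simple shortest path $\pi_j$ from $s$ to $t_j$ in $G-F_j$. The algorithm maintains a set of \emph{stored} paths and, for each $j$, a route $P_j$ from $s$ to $t_j$ that avoids $F_j$. Each piece is \emph{raw} or \emph{final}. The raw pieces of $P_j$ are edge-disjoint subpaths of $\pi_j$. A final piece is a single edge or a subpath of a stored path. Initially $P_j$ consists of the single raw piece $\pi_j$.

The \emph{load} of a vertex is the number of raw pieces, over all demands, that have it as an internal vertex. Each demand contributes at most one to this number. Raw pieces will only be cut, shortened or removed, so loads never increase.

The algorithm runs through $\Lambda=N,N/2,N/4,\dots$ as long as $\Lambda\ge1$. For each $\Lambda$ it runs through $h=n,\frac34n,(\frac34)^2n,\dots$ as long as $h\ge1$, and performs one \emph{round} for the pair $(\Lambda,h)$. There are at most $T$ rounds. Call a vertex \emph{heavy} if its load at the start of the round exceeds $\Lambda/2$. The following invariant will hold at the start of each round:
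\begin{quote}
(I) All loads are at most $\Lambda$, and every raw piece has at most $h$ heavy internal vertices.
\end{quote}
Let $\rho\le n^{2f+2}$ be the number of raw pieces at the start of the round. The round has four steps.

\paragraph{Step 1: cut.}
A raw piece is \emph{crowded} if it has $x>3h/4$ heavy internal vertices. If no piece is crowded, the round ends. One of these $x$ vertices is \emph{central} if at most $3x/4$ of the others lie on each side of it. A crowded piece has at least $x/2\ge h/3$ central vertices.

By (I) there are at most $2\rho h/\Lambda$ heavy vertices. So in any set of crowded pieces, a fraction of at least $\Lambda/(6\rho)$ share a central vertex. Choosing greedily, we find a set $X$ that contains a central vertex of every crowded piece and satisfies
\begin{equation}\label{eq:X}
|X|\le1+(6\rho/\Lambda)\ln\rho\le\lambda\rho/\Lambda .
\end{equation}
The last inequality uses $\rho>\Lambda/2$, which holds because a heavy vertex exists.

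Cut each crowded piece at \emph{one} of its central vertices in $X$. This gives two raw pieces, a \emph{front} followed by a \emph{back}. The fronts that end at the same vertex form a \emph{group}. A demand has at most one front in each group.

\paragraph{Step 2: classify.}
To a front $B$ that ends at position $e$ of $P_j$ we associate the item $(F_j,A,\mu)$, where $A$ is the part of $P_j$ \emph{before} $B$ and
\[
\mu(p)=\big\lfloor\log_{1+\delta}\big(c(P_j[p,e])/\gamma\big)\big\rfloor .
\]
Lemma~\ref{lm:cost} will show that the labels lie in $\{0,\dots,M-1\}$. A front $B'$ of the same group is a \emph{helper} of $B$ if its item helps the item of $B$. It is a \emph{substitute} for $B$ if, in addition, $B'$ itself avoids $F_j$. A front is \emph{good} if it has at least $\theta\Lambda$ substitutes, and \emph{bad} otherwise.

\paragraph{Step 3: store.}
Choose a set of demands such that every good front has a substitute belonging to a chosen demand, and every vertex is internal to at most $2\lambda/\theta$ raw pieces of chosen demands. Store all raw pieces of chosen demands that have at least two edges.

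To find the set, choose each demand independently with probability $\min\{1,\lambda/(\theta\Lambda)\}$. If this probability is $1$, both conditions hold. Otherwise, the substitutes of a given good front are all missed with probability at most $e^{-\lambda}$. By (I) and Chernoff's bound, a given vertex violates the second condition with probability at most $e^{-\lambda/3}$. By the union bound a trial succeeds with probability at least $1/2$, and we repeat until one does.

\paragraph{Step 4: reroute.}
Process each $P_j$ backwards, starting with its last good front. Let the current good front $B$ end at position $e$. Let $B'$ be a substitute for $B$ that belongs to a chosen demand $i$ and ends at position $e'$ of $P_i$. Let $p$ and $q$ witness that $B'$ is a helper of $B$. Replace $P_j[p,e]$ by $P_i[q,e']$, and declare all the inserted pieces final. Here $P_i$ always means the route as it was after Step~1. Continue with the last good front of $P_j$ that ends at or before $p$, if there is one.

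\medskip
The inserted part has the right endpoints and avoids $F_j$. By Step~3, its pieces are single edges or subpaths of stored paths. So the routes keep the form described above.

\subsection{The analysis}

\begin{lemma}\label{lm:invariant}
Invariant (I) holds in every round. After the last round, every raw piece is a single edge.
\end{lemma}
\begin{proof}
The invariant holds initially. After a round, each raw piece is contained in a front, a back, or a piece that was not crowded. So it has at most $3h/4$ heavy internal vertices. After the last round for a value $\Lambda$ this number is less than $1$, so all loads are at most $\Lambda/2$. After the last value of $\Lambda$ all loads are $0$.
\end{proof}

\begin{lemma}\label{lm:cost}
If $u$ cuts have been made so far in $P_j$ by Step~1, then
\[
c(P_j)\le(1+\epsilon/4)\big(w(\pi_j)+\gamma+2\gamma u\big).
\]
Moreover, all labels in Step~2 lie in $\{0,\dots,M-1\}$.
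\end{lemma}
\begin{proof}
Each cut adds $\gamma$ to the cost. Step~4 makes at most one replacement per cut of the round, and splitting $P_j$ at the position $p$ of a replacement adds at most $\gamma$. The replaced parts do not overlap, and the inequality between the labels gives $c(P_i[q,e'])\le(1+\delta)\,c(P_j[p,e])$. Thus a round with $u'$ cuts in $P_j$ turns a cost $c$ into at most $(1+\delta)(c+2\gamma u')$. The first claim follows from $(1+\delta)^T\le1+\epsilon/4$.

No vertex of $\pi_j$ is cut twice, so $u<n$ and $c(P_j)\le20n\gamma$. Also $c(P_j[p,e])\ge\gamma$ in Step~2, because this part contains the front. So the labels lie between $0$ and $\log_{1+\delta}(20n)<M$.
\end{proof}

\begin{lemma}\label{lm:bad}
A round has at most $\rho/T+2fN/\theta$ bad fronts.
\end{lemma}
\begin{proof}
Suppose that $x$ fronts of some group each have fewer than $2\theta\Lambda$ helpers. Corollary~\ref{cor:pairs}, applied to their items, gives $x^2/(2g)\le2\theta\Lambda x$, so $x\le4g\theta\Lambda$. By \eqref{eq:X}, all groups together contain at most $4g\theta\lambda\rho=\rho/T$ such fronts.

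For any other bad front of a demand $j$, at least $\theta\Lambda$ fronts of its group contain an edge of $F_j$. Every edge of a crowded piece has an endpoint that is internal to the piece. So by (I) an edge lies in at most $2\Lambda$ fronts, and at most $2f\Lambda$ fronts in total contain an edge of $F_j$. The fronts of $j$ lie in distinct groups. Hence $j$ has at most $2f/\theta$ bad fronts of this kind.
\end{proof}

\begin{lemma}\label{lm:cuts}
The total number of cuts, over all rounds and demands, is at most $UN/2$.
\end{lemma}
\begin{proof}
Every part replaced in Step~4 ends at the end of a piece. So Step~4 keeps a raw piece, removes it, or shortens it to a prefix, but never makes two raw pieces out of one.

Consider a good front. If it is processed in Step~4, it is removed. If it is skipped, its end lies strictly inside a replaced part that extends to the end of a later front, and so its back is removed. Thus the number of raw pieces grows by at most the number of bad fronts.

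By Lemma~\ref{lm:bad}, a round turns $\rho$ into at most $(1+1/T)\rho+2fN/\theta$. Initially $\rho=N$, and $(1+1/T)^T\le3$. So we always have $\rho\le3(N+2fTN/\theta)\le9fTN/\theta$. A round makes at most $\rho$ cuts, which gives the total $9fT^2N/\theta=UN/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tracks}]
By Lemma~\ref{lm:cuts}, at least half of the demands are cut at most $U$ times. For each of them, Lemma~\ref{lm:cost} gives
\[
c(P_j)\le(1+\epsilon/4)\big(w(\pi_j)+3\epsilon L/8\big)\le w(\pi_j)+\epsilon L .
\]
Such a route has at most $2L/\gamma=16U/\epsilon$ pieces. By Lemma~\ref{lm:invariant}, each is a single edge or a subpath of a stored path.

We repeat the algorithm on the remaining demands. After at most $\lambda$ executions none is left, and each vertex is internal to at most $\lambda T\cdot2\lambda/\theta\le K$ stored paths. Now delete the first and last edge of every stored path, and keep the result as a proper track if it has at least two edges. Stored paths are subpaths of the paths $\pi_j$, and only their internal vertices survive, so (a) and (b) hold. Each piece of a route splits into at most three pieces of the form required in (c). All routes have polynomially many edges by Lemma~\ref{lm:cost}, so the expected running time is $n^{O(f)}$.
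\end{proof}

\section{The \texorpdfstring{$f$-FT $(1+\epsilon)$-SSDO}{f-FT (1+epsilon)-SSDO}}\label{sec:ssdo}
Proposition~\ref{prop:tracks} provides a good route with few pieces, but a query still has to find one. Guessing the pieces one at a time would take time exponential in $K$. We instead search backwards from $t$, and arrange that every move ends on a track that contains a failed edge, or at $s$. There are few such tracks, so the search can be pruned after every move.

We keep the scale $L$ and the proper tracks of Proposition~\ref{prop:tracks}. A \emph{track} is a proper track, a single edge of $G$, or the one-vertex path $s$. From now on, each piece of a route is a subpath of a specified track, and it is stored in $O(1)$ words. Costs are taken with a new value of $\gamma$:
\[
\gamma=\epsilon L/K,\qquad \eta=\gamma/4 .
\]
For a vertex or a set of vertices $I$, let $c_F(I)$ be the minimum cost of a route from $s$ to $I$ that avoids $F$. For every demand,
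\begin{equation}\label{eq:start}
c_F(t)\le d_F(s,t)+2\epsilon L\le3L .
\end{equation}

A track is \emph{active} for $F$ if it contains an edge of $F$ or is the one-vertex path $s$. At most $D=f(K+1)+1$ tracks are active. For a vertex $y$ of a track $Q$, let
\[
\Psi_F(Q,y)=\min\big\{c_F(x)+w(Q[x,y])\big\},
\]
where $x$ ranges over the vertices at or before $y$ on $Q$ such that $Q[x,y]$ avoids $F$. In other words, a last piece along $Q$ does not pay the charge $\gamma$.

\subsection{The preprocessing algorithm}
Let $I$ be a set of vertices with $s\notin I$. An \emph{entry} for $I$ is a pair $(Q,R)$, where $Q$ is a track and $R$ is a route with at most $3L/\gamma$ pieces from a vertex $y$ of $Q$ to a vertex of $I$. The entry is \emph{valid} for $F$ if $Q$ is active for $F$ and $R$ avoids $F$. It \emph{serves} $F$ if it is valid and
\begin{equation}\label{eq:serve}
\Psi_F(Q,y)+w(R)\le c_F(I)-\gamma+\eta .
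\end{equation}
For each $F$ with $c_F(I)\le3L$, fix a route $P_F$ that attains $c_F(I)$. Call $F$ \emph{regular} for $I$ if the track of the last piece of $P_F$ is not active for $F$.

\begin{lemma}\label{lm:table}
There is a table of $\kappa^{O(f^3)}$ entries for $I$ such that every regular failure set is served by one of them. It can be computed in time $n^{O(f)}$.
\end{lemma}
\begin{proof}
Let $g'=g(f,\lfloor3L/\eta\rfloor+1)$ and $\sigma=1/(8g'\max\{D,3L/\gamma\})$, so that $1/\sigma=\kappa^{O(f^2)}$. We show that, for any nonempty family of regular failure sets, some entry serves a fraction $\sigma^{f+3}/2$ of the family. There are at most $n^{2f}$ failure sets, so applying this repeatedly to those not yet served proves the lemma.

\emph{Labels.} Let $Q_1(F)$ and $Q_2(F)$ be the tracks of the last and the second last piece of $P_F$. Let $a_F$ and $b_F$ be the positions where the second last piece starts and ends. If $P_F$ has only one piece, put $Q_2(F)=Q_1(F)$ and $a_F=b_F=0$. For $p\le b_F$ define
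\[
\nu_F(p)=
\begin{cases}
c(P_F[p,a_F])+w(P_F[a_F,\cdot])&\text{if }p<a_F,\\
w(P_F[p,\cdot])&\text{otherwise.}
\end{cases}
\]
This function is non-increasing and at most $3L$. Moreover,
\begin{equation}\label{eq:gain}
c(P_F[0,p])+\nu_F(p)\le c_F(I)-\gamma .
\end{equation}
Indeed, if $p<a_F$, the left side charges at most one piece twice and does not charge the last two. Otherwise it charges no piece twice and does not charge the last one.

\emph{Shrinking the family.} Split the given family according to whether $Q_2(F)$ is active for $F$, and let $\U$ be the larger part. We will shrink $\U$ at most $f+2$ times, keeping a fraction of at least $\sigma$ each time. We also maintain a set $\Z$ of tracks that are active for all members of $\U$. Initially $\Z$ contains only the one-vertex path $s$. We repeat the following three steps.

\smallskip\noindent
\textbf{(1)} Suppose that for some $r\in\{1,2\}$ the map $Q_r$ is not constant on $\U$, but takes the same value on at least $\sigma|\U|$ members. Then keep only those members and start again from (1). This happens at most twice overall.

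\smallskip\noindent
\textbf{(2)} Otherwise, we choose for each $F\in\U$ a position $y_F$ of $P_F$ and a track $Q(F)$ through its vertex. Call $\U$ \emph{special} if $Q_2$ is constant on $\U$ and its value is active for all members. In that case let $y_F=b_F$ and $Q(F)=Q_2(F)$. If $\U$ is not special, let $y_F$ be the last position $p\le a_F$ whose vertex lies on a track of $\Z$, and let $Q(F)$ be such a track. In both cases $Q(F)$ is active for all members of $\U$.

Consider the items $(F,P_F[0,y_F],\lfloor\nu_F/\eta\rfloor)$ for $F\in\U$. By Corollary~\ref{cor:pairs}, there are at least $|\U|^2/(2g')$ pairs $(E,F)$ such that $E$ helps $F$. Discard a pair if $Q_1(E)$ is active for $F$. If $\U$ is not special, also discard it if $Q_2(E)$ is active for $F$.

Each rule discards at most $D\sigma|\U|^2\le|\U|^2/(8g')$ pairs. If the map $Q_r$ in question is not constant, this holds because (1) does not apply. If it is constant, the rule discards nothing: for $r=1$ by regularity, and for $r=2$ by the initial split and because $\U$ is not special. Hence there are $E\in\U$ and $\U'\subseteq\U$ with $|\U'|\ge|\U|/(4g')$ such that all pairs $(E,F)$ with $F\in\U'$ remain. Let $Q=Q(E)$ and $R=P_E[y_E,\cdot]$, and let $y$ be the first vertex of $R$.

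We claim that $(Q,R)$ serves every $F\in\U'$ that $R$ avoids. Let $p$ and $q$ witness that $E$ helps $F$. Put $x=\max\{q,a_E\}$ if $\U$ is special, and $x=y_E$ otherwise. The route $P_F[0,p]\circ P_E[q,x]$ avoids $F$, and $P_E[x,y_E]$ is a subpath of $Q$ that avoids $F$. Also $x\le a_E$ or $x=q$. Therefore
\begin{align*}
\Psi_F(Q,y)+w(R)&\le c(P_F[0,p])+c(P_E[q,x])+w(P_E[x,\cdot])\\
&\le c(P_F[0,p])+\nu_E(q)\\
&\le c(P_F[0,p])+\nu_F(p)+\eta ,
\end{align*}
and \eqref{eq:gain} proves the claim. If $R$ avoids at least half of the members of $\U'$, we stop, since the entry serves at least $|\U|/(8g')\ge\sigma|\U|$ members.

\smallskip\noindent
\textbf{(3)} Otherwise, $R$ contains an edge of $F$ for at least $|\U|/(8g')$ members $F\in\U'$. By the discarding rules, $\U$ is not special and these edges lie in $P_E[y_E,a_E]$. By the choice of $y_E$, no edge of this part has its head on a track of $\Z$, so none belongs to a track of $\Z$. This part has at most $3L/\gamma$ pieces, so one of them contains an edge of $F$ for at least $\sigma|\U|$ members $F$. Keep only those members, add the track of that piece to $\Z$, and return to (1).

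\smallskip
Each execution of (3) increases, for every remaining $F$, the number of edges of $F$ that lie on tracks of $\Z$. So (3) is executed at most $f$ times, and the process stops with an entry that serves a fraction $\sigma^{f+3}/2$ of the original family. The routes $P_F$ are shortest paths in the graph whose edges are the pieces that avoid $F$. All the other steps can be done by enumeration in time $n^{O(f)}$.
\end{proof}

\subsection{The data structure.}
Divide each proper track into \emph{blocks} of consecutive vertices, according to the value of $\lfloor\ell/\eta\rfloor$, where $\ell$ is the distance along the track from its first vertex. A block has length less than $\eta$, and a track has at most $1+L/\eta$ blocks. Build a balanced binary tree over the vertices of each block. A \emph{window} is the set of vertices below a node of one of these trees, or a single vertex of $G$ other than $s$. Every interval of a block is a union of $O(\log n)$ windows. By Proposition~\ref{prop:tracks}(b), there are $O(nK)$ windows, of total cardinality $O(nK\log n)$.

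For the scale $L$ we store:
\begin{itemize}
\item the proper tracks with their prefix lengths, blocks and trees, and for each vertex its occurrences on proper tracks;
\item for each window $I$, the table of Lemma~\ref{lm:table};
\item for each window $I$, the occurrences of its vertices on proper tracks, sorted by track and position.
\end{itemize}
The total size is $n\kappa^{O(f^3)}$. Tracks that are single edges are stored only where they appear in a table.

Given $F$, we find the active tracks, and the positions of the failed edges on them, from the occurrences of the endpoints of these edges. The \emph{segments} of an active proper track are obtained by splitting its blocks at the failed edges. The segments of any other active track are its single vertices. There are $\kappa^{O(f)}$ segments. Each avoids $F$ and has length less than $\eta$.

\begin{lemma}\label{lm:list}
Given a window $I$ and a failure set $F$, we can compute in time $\kappa^{O(f^3)}$ a list $\mathcal{E}(I,F)$ of entries that are valid for $F$. If $c_F(I)\le3L$, one of them serves $F$.
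\end{lemma}
\begin{proof}
We first list the valid entries of the table of $I$. A piece is tested by comparing its end positions with the positions of the failed edges on its track. Next, for each segment $S$ of each active proper track $Q$, we find by binary search the last vertex $y$ of $S$ that belongs to $I$, if there is one. We list the entry formed by $Q$ and the empty route at $y$.

Assume $c_F(I)\le3L$. If $F$ is regular, Lemma~\ref{lm:table} applies. Otherwise the last piece of $P_F$ is $Q[x,x']$, where $Q$ is active and $x'\in I$. This piece has an edge and avoids $F$, so $Q$ is proper. Let $y$ be the vertex found for the segment of $Q$ that contains $x'$. Then $y$ is not before $x'$, and $Q[x,y]$ avoids $F$. Hence
\[
\Psi_F(Q,y)\le c_F(x)+w(Q[x,x'])+\eta\le c_F(I)-\gamma+\eta .\qedhere
\]
\end{proof}

A query $(t,F)$ with $t\ne s$ is handled by Algorithm~\ref{alg:query}. A \emph{state} $(S,v,\ell)$ consists of a segment $S$, a vertex $v\in S$, and the length $\ell$ of a known walk from $v$ to $t$ that avoids $F$. The initial state uses $\{t\}$ as its segment. We write $S_{\le v}$ for the set of vertices of $S$ up to and including $v$. If $v\ne s$, then $s\notin S$, and $S_{\le v}$ is a union of $O(\log n)$ windows.

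\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{The query $(t,F)$ at scale $L$.}\label{alg:query}
$\Sigma_0\gets\{(\{t\},t,0)\}$\;
\For{$r=1,\dots,\lfloor3L/\eta\rfloor+1$}{
  $\Sigma_r\gets\emptyset$\;
  \For{$(S,v,\ell)\in\Sigma_{r-1}$ with $v\ne s$, and each of the $O(\log n)$ windows $I$ forming $S_{\le v}$}{
    \For{$(Q,R)\in\mathcal{E}(I,F)$, and each segment $S'$ of $Q$}{
      let $R$ run from $y$ to $z\in I$\;
      let $v'$ be the last vertex of $S'$ that is at or before $y$ on $Q$\;
      \If{$v'$ exists and $Q[v',y]$ avoids $F$}{
        add $\big(S',v',\,w(Q[v',y])+w(R)+w(S[z,v])+\ell\big)$ to $\Sigma_r$\;
      }
    }
  }
  delete from $\Sigma_r$ the states with $\ell>3L$\;
  among the states of $\Sigma_r$ with the same $S$ and $\lfloor\ell/\eta\rfloor$, keep one whose vertex is last on $S$\;
}
\Return the least $\ell$ of a state with vertex $s$ in any $\Sigma_r$, or $\infty$ if there is none\;
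\end{algorithm}

\begin{lemma}\label{lm:query}
Algorithm~\ref{alg:query} takes time $\kappa^{O(f^3)}$. A finite answer is the length of a walk from $s$ to $t$ in $G-F$. If $d_F(s,t)\le L$, the answer is at most $d_F(s,t)+2\epsilon L$.
\end{lemma}
\begin{proof}
There are $\kappa^{O(f)}$ iterations, and $\kappa^{O(f)}$ states survive each of them. The time bound follows from Lemma~\ref{lm:list}. A new state prepends $Q[v',y]\circ R\circ S[z,v]$, which avoids $F$, to the walk of an old state. This proves the second claim.

For the last claim, define the \emph{potential} of $(S,v,\ell)$ as $c_F(S_{\le v})+\ell$. The initial state has potential $c_F(t)\le3L$ by \eqref{eq:start}. Suppose that $\Sigma_{r-1}$ contains a state $(S,v,\ell)$ with $v\ne s$ and potential $\varphi\le3L$. We show that $\Sigma_r$ contains a state of potential at most $\varphi-\eta$.

One of the windows $I$ that form $S_{\le v}$ has $c_F(I)=c_F(S_{\le v})\le3L$. By Lemma~\ref{lm:list}, some $(Q,R)\in\mathcal{E}(I,F)$ serves $F$. Let $x$ attain the minimum in $\Psi_F(Q,y)$, and let $S'$ be the segment of $Q$ that contains $x$. The vertex $v'$ chosen for $S'$ lies between $x$ and $y$, so a state is created. By \eqref{eq:serve}, its potential is at most
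\[
c_F(x)+w(Q[x,y])+w(R)+\eta+\ell\le c_F(I)-\gamma+2\eta+\ell=\varphi-2\eta .
\]
In particular its length is at most $3L$. It may be dropped in favour of another state on $S'$. That state has a vertex that is no earlier, and its length is larger by less than $\eta$, so its potential is at most $\varphi-\eta$.

Potentials are non-negative. So within $\lfloor3L/\eta\rfloor+1$ iterations we obtain a state with vertex $s$ and potential at most $c_F(t)$. Its length is at most $c_F(t)$, and \eqref{eq:start} completes the proof.
\end{proof}

It remains to combine the scales.

\begin{theorem}\label{thm:ssdo}
Let $G$ be a directed or undirected $n$-vertex graph with weights in $\{0\}\cup[1,W]$ and source $s$. For all $f\ge1$ and $0<\epsilon\le1$, there is a $(1+\epsilon)$-SSDO that tolerates any $f$ edge or vertex failures and has size $n\,\kappa^{O(f^3)}\log(nW)$ and query time $\kappa^{O(f^3)}\log\log(4nW)$. It is built in expected time $n^{O(f)}\log(nW)$ and is correct on every query. After a query it can list, in order and in constant time per edge, a walk in $G-F$ of the reported length. Furthermore, $G$ has an $f$-FT $(1+\epsilon)$-ASPT with $n\,\kappa^{O(f^3)}\log(nW)$ edges.
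\end{theorem}
\begin{proof}
By Section~\ref{sec:notation}, it suffices to treat edge failures in directed graphs. Build the structure above for $L=\frac14,\frac12,1,\dots$, up to the first value that is at least $nW$. Consider a query with $t\ne s$, and let $d=d_F(s,t)$. Say that scale $L$ \emph{succeeds} if its answer is at most $(1+2\epsilon)L$. By Lemma~\ref{lm:query}, every scale $L\ge d$ succeeds.

If the largest scale fails, then $d=\infty$. If the smallest succeeds, its answer is less than $1$, and therefore equals $0$. Otherwise, binary search finds a scale $L$ that succeeds while $L/2$ fails; this does not require success to be monotone in $L$. Then $d>L/2$. The answer at scale $L$ is at most $d+2\epsilon L$: by Lemma~\ref{lm:query} if $d\le L$, and by the definition of success if $d>L$. So it is at most $(1+4\epsilon)d$, and we run the construction with $\epsilon/4$ in place of $\epsilon$.

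If each state remembers how it was created, we obtain the walk as a list of pieces, whose edges can be read from the stored tracks. Every edge of the walk lies on a proper track or in a table entry. These edges form the required subgraph.
\end{proof}

\section{The \texorpdfstring{$f$-FT $(2k-1+\epsilon)$-APDO}{f-FT (2k-1+epsilon)-APDO}}\label{sec:apdo}
In this section $G$ is undirected, and a failure set consists of at most $f$ edges and vertices. A failed vertex is at distance $\infty$ from every vertex, itself included. We may assume $k\le\lceil\log n\rceil$, since larger values do not reduce the claimed size. Let $\xi=\epsilon/(8k^2)$.

As in \cite{TZ05}, take sets $V(G)=V_0\supseteq V_1\supseteq\dots\supseteq V_k=\emptyset$, where for $1\le i<k$ the set $V_i$ keeps each vertex of $V_{i-1}$ independently with probability $n^{-1/k}$. For $0\le i<k$, the \emph{bunch} and the \emph{inner bunch} of $u$ under $F$ are
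\begin{align*}
B_i^F(u)&=\{z\in V_i: d_F(u,z)<d_F(u,V_{i+1})\},\\
\widehat B_i^F(u)&=\{z\in V_i: (1+\xi)\,d_F(u,z)<d_F(u,V_{i+1})\}.
\end{align*}

With probability at least $1/2$, all bunches have size at most $b=\lceil\lambda n^{1/k}\rceil$. Indeed, for $i<k-1$, a larger bunch requires that the $b$ vertices of $V_i$ closest to $u$ in $G-F$ all miss $V_{i+1}$. This has probability at most $e^{-\lambda}$, and there are $n^{O(f)}$ triples $(u,F,i)$. For $i=k-1$, apply Markov's inequality to $|V_{k-1}|$. We resample until the bound holds.

The next lemma controls the inner bunches for all failure sets at once. Let $\widehat B_i(u)=\bigcup_F\widehat B_i^F(u)$.

\begin{lemma}\label{lm:bunch}
For all $u$ and $i$, we have $|\widehat B_i(u)|\le n^{1/k}\kappa^{O(f)}\log(nW)$.
\end{lemma}
\begin{proof}
For each $z\in\widehat B_i(u)$, fix $F_z$ with $z\in\widehat B_i^{F_z}(u)$, and fix a shortest path $A_z$ from $u$ to $z$ in $G-F_z$. Divide these vertices into $O(\log(nW))$ classes: one with $w(A_z)=0$, and one with $L\le w(A_z)<2L$ for each power of two $L$ in $[1,nW]$.

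Fix a class $J$. Label position $p$ of $A_z$ by $\lfloor w(A_z[p,\cdot])/(\xi L)\rfloor$, or by $0$ in the class of length zero. In the split graph with source $u^-$, this defines one item for each $z\in J$, with at most $2f$ failed edges. Let $g''=g(2f,\lfloor2/\xi\rfloor+1)=\kappa^{O(f)}$. By Corollary~\ref{cor:pairs}, some $z\in J$ is helped by at least $|J|/(2g'')$ members $z'$ of $J$.

For each such $z'$, the walk $A_z[0,p]\circ A_{z'}[q,\cdot]$ avoids $F_z$. By the inequality between the labels, its length is at most $w(A_z)+\xi L$, or is $0$ in the class of length zero. Thus
\[
d_{F_z}(u,z')\le(1+\xi)\,d_{F_z}(u,z)<d_{F_z}(u,V_{i+1}).
\]
So all these vertices $z'$ lie in the single bunch $B_i^{F_z}(u)$, and $|J|\le2g''b$.
\end{proof}

For $z\in V_i$, define the \emph{cluster} $C_i(z)=\{u: z\in\widehat B_i(u)\}$. It does not depend on a failure set.

\begin{lemma}\label{lm:cluster}
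If $z\in\widehat B_i^F(u)$, then every shortest path from $z$ to $u$ in $G-F$ lies in $G[C_i(z)]$.
\end{lemma}
\begin{proof}
For a vertex $x$ of such a path,
\begin{align*}
d_F(x,V_{i+1})&\ge d_F(u,V_{i+1})-d_F(u,x)\\
&>(1+\xi)\,d_F(u,z)-d_F(u,x)\ \ge\ (1+\xi)\,d_F(x,z).
\end{align*}
Hence $z\in\widehat B_i^F(x)$, and so $x\in C_i(z)$.
\end{proof}

The oracle stores the following instances of Theorem~\ref{thm:ssdo}, all with stretch $1+\xi$.
\begin{itemize}
\item For each nonempty cluster $C_i(z)$, a \emph{cluster oracle} for $G[C_i(z)]$ with source $z$, together with a sorted list of the cluster. Note that $z\in C_i(z)$ by Lemma~\ref{lm:cluster}.
\item For each $i<k$, a \emph{level oracle}. Its graph is the directed version of $G$ with a new source, which has an edge of weight $0$ to each vertex of $V_i$. It tolerates $2f$ failures.
\end{itemize}

On a query $(u,v,F)$, we do the following for each $i<k$ and each $(x,y)\in\{(u,v),(v,u)\}$. We query the $i$-th level oracle for $x$. If the answer is finite, the first edge of the reported walk identifies a \emph{pivot} $z\in V_i$, and the rest is a walk from $z$ to $x$. If $y\in C_i(z)$, we query the cluster oracle of $C_i(z)$ for $y$, passing the failures that lie in $G[C_i(z)]$. The sum of the two answers is a \emph{candidate}. We return the least candidate, or $\infty$ if there is none. Every finite candidate is the length of a walk between $u$ and $v$ in $G-F$.

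\begin{lemma}\label{lm:stretch}
If $\Delta=d_F(u,v)$ is finite, then some candidate is at most $(2k-1+\epsilon)\Delta$.
\end{lemma}
\begin{proof}
Let $h_i=\min\{d_F(u,V_i),d_F(v,V_i)\}$, so that $h_0=0$ and $h_k=\infty$. Choose $i<k$ such that the inequality $h_j\le j(1+\xi)^{2j}\Delta$ holds for $j=i$ and fails for $j=i+1$. Let $x\in\{u,v\}$ attain $h_i$, let $y$ be the other vertex, and let $z$ be the pivot of $x$ at level $i$. The level oracle answers at most $(1+\xi)h_i$, so
\[
d_F(y,z)\le(1+\xi)h_i+\Delta .
\]
If $z\notin\widehat B_i^F(y)$, then
\[
h_{i+1}\le d_F(y,V_{i+1})\le(1+\xi)\,d_F(y,z)\le(i+1)(1+\xi)^{2i+2}\Delta ,
\]
contrary to the choice of $i$. So $z\in\widehat B_i^F(y)$. By Lemma~\ref{lm:cluster}, the cluster oracle answers at most $(1+\xi)\,d_F(y,z)$. The candidate is therefore at most
\[
(1+\xi)h_i+(1+\xi)\big((1+\xi)h_i+\Delta\big)\le(2i+1)(1+\xi)^{2i+2}\Delta\le(2k-1)(1+\xi)^{2k}\Delta .
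\]
Finally, $(1+\xi)^{2k}\le1+4k\xi=1+\epsilon/(2k)$.
\end{proof}

\begin{theorem}\label{thm:apdo}
Let $G$ be an undirected $n$-vertex graph with weights in $\{0\}\cup[1,W]$. For all integers $k,f\ge1$ and all $0<\epsilon\le1$, there is a $(2k-1+\epsilon)$-APDO that tolerates any $f$ edge or vertex failures and has size $n^{1+1/k}\kappa^{O(f^3)}\log^2(nW)$ and query time $\kappa^{O(f^3)}\log\log(4nW)$. It is built in expected time $n^{O(f)}\log(nW)$ and is correct on every query. It can output a walk of the reported length in additional time proportional to its number of edges.
\end{theorem}
\begin{proof}
The stretch is given by Lemma~\ref{lm:stretch}. By Lemma~\ref{lm:bunch},
\[
\sum_{i,z}|C_i(z)|=\sum_{i,u}|\widehat B_i(u)|\le n^{1+1/k}\kappa^{O(f)}\log(nW).
\]
Since $1/\xi=\kappa^{O(1)}$, each instance of Theorem~\ref{thm:ssdo} takes $\kappa^{O(f^3)}\log(nW)$ words per vertex of its graph. This gives the size. A query makes at most $4k$ single-source queries and $O(kf)$ searches in sorted lists. The bunches are computed by enumerating the failure sets, and at most $k(n+1)$ single-source oracles are built.
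\end{proof}

\section{A lower bound on the size of \texorpdfstring{$f$-FT}{f-FT} ASPT and SSDO}\label{sec:lower}
For $0<\epsilon\le1$ the stretch in Theorem~\ref{thm:apdo} is below $2k+1$. So its factor $n^{1+1/k}$ is necessary under the girth conjecture, even without failures \cite{TZ05}. In Theorem~\ref{thm:ssdo}, a factor exponential in $f$ and a factor $\log W$ are necessary at the same time. This follows by combining the binary tree of \cite{BCR18} with a path of increasingly cheap exits, of the kind used for one failure in \cite{DTCR08,BGLP16,BCHR20}. We include the argument for completeness.

\begin{theorem}
Let $h=1+\lfloor\log_{1+2\epsilon}W\rfloor$, and suppose that $2^fh\le n/2$. On directed $n$-vertex graphs with weights in $\{0\}\cup[1,W]$, in the worst case:
\begin{enumerate}
\item an $f$-FT $(1+\epsilon)$-ASPT needs at least $2^{f-2}hn$ edges;
\item an $f$-FT $(1+\epsilon)$-SSDO needs $\Omega(2^fhn)$ bits, whatever its query time.
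\end{enumerate}
\end{theorem}
\begin{proof}
Take a complete binary tree of depth $f-1$, directed away from its root $s$. Let each leaf be the first vertex of its own directed path $u_1,\dots,u_h$. All these edges have weight $0$. At most $2^fh\le n/2$ vertices have been used, and the remaining ones are sinks. From each $u_i$ to each sink $t$ there is an optional edge of weight $x_i=(1+2\epsilon)^{h-i}$. There are at least $2^{f-2}hn$ optional edges.

Fix one of them, say $(u_i,t)$. Let $F$ consist of the $f-1$ tree edges that leave the path from $s$ to $u_1$, together with $(u_i,u_{i+1})$ if $i<h$. If the optional edge is present, then $d_F(s,t)=x_i$. If it is absent, then $d_F(s,t)\ge(1+2\epsilon)x_i$. So when all optional edges are present, an ASPT must keep them all. Likewise, the answers of an oracle determine which optional edges are present, so different subsets of them require different oracles.
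\end{proof}

\end{document}
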